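\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\T}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tm}{\mathrm{tm}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\uni}{\mathrm{uni}}
\newcommand{\fun}{{\varphi\text{-}\mathrm{uni}}}
\newcommand{\loc}{\mathrm{loc}}

\title{Wiles defect of Hecke algebras at primes dividing the level}
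\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Wiles defect of a $p$-adic Hecke algebra at a newform $f$ is the difference between two measures of the congruences that $f$ satisfies. B\"ockle, Khare and Manning wrote it as a sum of explicit local terms when $f$ has weight two and level prime to $p$. They also showed that the cohomology of a Shimura curve has the same defect as its Hecke algebra.

For $p\ge5$ we determine both defects when the level is exactly divisible by $p^2$, with no genericity hypothesis at $p$. The local deformation ring at $p$ is Cohen--Macaulay but need not be a complete intersection, and it contributes a new explicit term. The two defects no longer agree, and we compute their difference. As an application we prove, at every prime $p\ge5$, the conjecture of Agashe, Ribet and Stein on the ratio of the congruence number of an elliptic curve to its modular degree.
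\end{abstract}

\section{Introduction}

Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and ramification index $e$. A newform $f$ defines an augmentation $\lambda:\T\to\cO$ of a Hecke algebra, and an idempotent $\mathbf 1_f\in\T[1/p]$. The numerical criterion of Wiles \cite{Wiles} compares the cotangent space $\Phi_\lambda(\T)=\ker\lambda/(\ker\lambda)^2$ with the congruence module $\Psi_\lambda(\T)$, whose length is the least $n$ such that $\varpi^n\mathbf 1_f\in\T$. The \emph{Wiles defect}
\[
\delta_\lambda(\T)=\frac{\ell_\cO(\Phi_\lambda(\T))-\ell_\cO(\Psi_\lambda(\T))}{e}
\]
vanishes exactly when $\T$ is a complete intersection. The defect $\delta_\lambda(H)$ of the cohomology $H$ of a Shimura curve is given by the same formula, using instead the least $n$ such that $\varpi^n\mathbf 1_f$ preserves $H$.

B\"ockle, Khare and Manning \cite{BKM} proved that $\delta_\lambda(\T)$ is a sum of defects of local deformation rings, and they computed these at primes different from $p$. In their work $p$ does not divide the level, so that the ring at $p$ is smooth. They leave open the computation of local defects at $p$. We carry it out at level $\Gamma_0(p^2)$, which for $p\ge5$ is the level of every elliptic curve with additive reduction at $p$.

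\subsection{The main theorem over $\Q$}

Let $p\ge5$, and let $f\in S_2(\Gamma_0(p^2NQ))$ be a newform with coefficients in $\cO$. Here $p$, $N$ and $Q$ are pairwise coprime, and $Q$ is a product of an even number of distinct primes, possibly none. Let $\rho:G_\Q\to\GL_2(\cO)$ be the associated representation, whose determinant is the cyclotomic character $\varepsilon$. We attach the following integers to $\rho$.
\begin{itemize}
\item For $\ell\,\|\,NQ$, let $n_\ell$ be the largest $n$ such that $\rho|_{G_{\Q_\ell}}$ is scalar modulo $\varpi^n$.
\item Let $n_p$ be the largest $n$ such that $\rho|_{G_{\Q_p}}$ is tamely ramified modulo $\varpi^n$. As an exception, put $n_p=0$ if $\rhobar|_{G_{\Q_p}}$ is irreducible and has a finite flat quadratic twist.
\item Let $n'_p$ be the largest $n\le e$ such that, modulo $\varpi^n$, a quadratic twist of $\rho|_{G_{\Q_p}}$ is a finite flat extension of $1$ by $\varepsilon$.
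\end{itemize}
The trivial twist counts as a quadratic twist.

The weight two lifts of $\rhobar|_{G_{\Q_p}}$ of conductor dividing $p^2$ form a chain of components $C_{-1},C_0,\dots,C_p$, most of them empty, which are listed in \S\ref{sec:galois}. The representation $\rho$ lies on exactly one $C_i$, and $i\ge1$. For $j\ne i$ let $d_j$ be the largest $n$ such that $\rho\bmod\varpi^n$ lies on $C_j$. We put $d_j=0$ if $C_j$ is empty or $j$ is out of range. The two neighbours of $i$ are
\[
i^*=i+(-1)^i,\qquad i'=i-(-1)^i .
\]

\begin{theorem}\label{thm:intro}
Assume that $\rhobar|_{G_{\Q(\zeta_p)}}$ is absolutely irreducible. Let $X_0^Q(p^2N)$ be the Shimura curve of discriminant $Q$ and level $\Gamma_0(p^2N)$. Let $\T$ be the local component at $f$ of the $\cO$-algebra generated by the operators $T_n$, $p\nmid n$, on $H^1(X_0^Q(p^2N),\cO)$, and let $H$ be the corresponding summand of the cohomology. Then
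\begin{align}
\delta_\lambda(\T)&=\frac{n_p+n'_p}{e}+\sum_{q\mid Q}\frac{2n_q}{e}+\sum_{\ell\,\|\,N}\frac{3n_\ell}{e},\label{eq:ring}\\
\delta_\lambda(H)&=\delta_\lambda(\T)+\frac{\max(0,\,d_{i'}-d_{i^*})}{e}.\label{eq:module}
\end{align}
\end{theorem}

The two sums in \eqref{eq:ring} are those of \cite{BKM}. The terms at $p$ in both formulas are new. We prove \eqref{eq:ring} over totally real fields in Theorem~\ref{thm:main}, which extends \cite[Theorem 6.5]{BKM}.

For an optimal elliptic curve $A/\Q$ of conductor $N_A$ and $Q=1$, the difference of the two defects is $\ord_p(r_A/m_A)$, where $r_A$ is the congruence number and $m_A$ is the modular degree. Agashe, Ribet and Stein \cite{ARS} proved that it vanishes if $p^2\nmid N_A$. They conjectured that $\ord_p(r_A/m_A)\le\frac12\ord_p(N_A)$ for all $p$ \cite[Conjecture 2.2]{ARS}.

\begin{theorem}\label{thm:ARS}
Let $A/\Q$ be an optimal elliptic curve and let $p\ge5$.
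\begin{enumerate}
\item We have $\ord_p(r_A/m_A)\le\frac12\ord_p(N_A)$.
\item Suppose that $A[p]$ is absolutely irreducible over $\Q(\zeta_p)$. Then $p$ divides $r_A/m_A$ if and only if one of the following holds:
\begin{itemize}
\item $A$ has Kodaira type $\mathrm{II}$, $\mathrm{III}$ or $\mathrm{IV}$ at $p$;
\item $A$ has type $\mathrm I_0^*$, and a quadratic twist with good reduction at $p$ has $a_p\not\equiv\pm1\pmod p$.
\end{itemize}
\end{enumerate}
\end{theorem}

Part (1) has no hypothesis on $A[p]$, so it includes the Eisenstein primes.

\subsection{Ideas of the proof}

Each $C_j$ is known, and is either smooth or a hypersurface $xy=p$. The defect comes from the way in which the $C_j$ meet. We show that their union is obtained by gluing each one to the next along a divisor, with no further congruences. For semisimple $\rhobar|_{G_{\Q_p}}$ the proof uses two lifts that become sums of characters over $\Q_{p^2}$. They agree modulo $p$, and their difference is a tangent vector that is not tangent to the component between them.

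The glued ring is a hypersurface section of a Stanley--Reisner ring, whose defect can be found by hand. The local-global principle of \cite{BKM} then gives \eqref{eq:ring}.

The cohomology at level $p^2$ splits integrally according to the pairs $\{i,i^*\}$, so it misses the congruences between $C_i$ and $C_{i'}$. We show, mainly by intersection theory on the modular curve, that it misses nothing else. This gives \eqref{eq:module}. The missed congruences hold only modulo $p$, and this gives Theorem~\ref{thm:ARS}(1).

\subsection{Context and earlier work}

Iyengar, Khare and Manning developed congruence modules in higher codimension \cite{IKM} and used them to refine the formulas of \cite{BKM}, still with a smooth ring at $p$ \cite{IKM2}. In \cite{IKM2} they announce joint work with Diamond relating local congruence ideals at $p$ to Tamagawa ideals. Moakher \cite{Mo} computes further local defects away from $p$, and Khan and Maithani \cite{KhM} treat determinantal rings. Failure of multiplicity one and the ratio of congruence and modular exponents are studied in \cite{ARS,Ha}.

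The rings for a single tame type go back to Savitt \cite{Sa}. For generic $\rhobar$, the gluing of the types in one projective envelope, which here means two adjacent types, was studied by Le \cite{Le}. We need the whole chain, including the non-generic cases and the Steinberg components. Our cyclicity argument in Proposition~\ref{prop:edge} follows Emerton, Gee and Savitt \cite{EGS}. Lemma~\ref{lem:neron} is in the spirit of work on the Manin constant by Edixhoven \cite{Ed} and by \v Cesnavi\v cius, Neururer and Saha \cite{CNS}.

Wildly ramified types are not treated here. Thus we do not determine the defect when $p^3$ divides the level, and we do not prove the conjecture of \cite{ARS} at $2$ and $3$.

\subsection{Plan of the paper}

Section~\ref{sec:algebra} contains the commutative algebra. In \S\ref{sec:galois} we recall the local deformation rings, and in \S\ref{sec:local} we glue them and compute the local defect. The defect of Hecke algebras is found in \S\ref{sec:global}. In \S\ref{sec:coh} we treat cohomology and prove Theorem~\ref{thm:ARS}.

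\subsection{Notation}

Throughout, $p\ge5$. The residue field of $\cO$ is $k$, and $W=W(k)$. Defects do not change when $\cO$ is enlarged, so we assume that $k$ contains $\F_{p^2}$ and all relevant eigenvalues. We normalize $\ord(\varpi)=1$. For an ideal $\mathfrak a$ of a ring with augmentation $\lambda$, put $\ord_\lambda(\mathfrak a)=\ell_\cO(\cO/\lambda(\mathfrak a))$; the same notation is used for the closed subscheme defined by $\mathfrak a$. The fundamental characters of levels one and two, and their Teichm\"uller lifts, are $\omega$ and $\omega_2$. Numbered references to \cite{BKM} are to the arXiv version of August 2021.

\section{Wiles defect for a chain of affine spaces}\label{sec:algebra}

Let $\mathcal C_\cO$ be the category of pairs $(R,\lambda)$, where $R$ is a complete Noetherian local $\cO$-algebra which is flat and Cohen--Macaulay, and $\lambda:R\to\cO$ is a formally smooth point of $R[1/p]$. In \cite[\S3]{BKM} the Wiles defect is extended to $\mathcal C_\cO$, with the following properties.
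\begin{description}
\item[(D1)] If $\theta$ is a regular sequence in $\ker\lambda$ and $R/\theta\in\mathcal C_\cO$, then $\delta_\lambda(R/\theta)=\delta_\lambda(R)$. There is such a $\theta$ with $R/\theta$ finite over $\cO$.
\item[(D2)] The defect vanishes on complete intersections, and it is additive for completed tensor products of reduced rings.
\end{description}
We write $\Phi_\lambda(R)=\ker\lambda/(\ker\lambda)^2$ in any dimension. For a surjection $R\to R'$ in $\mathcal C_\cO$ between rings of the same dimension, put
\[
\Delta(R,R')=\ell_\cO\big(\ker(\Phi_\lambda(R)\to\Phi_\lambda(R'))\big)-e\,\delta_\lambda(R)+e\,\delta_\lambda(R').
\]

\begin{lemma}\label{lem:Delta}
The number $\Delta(R,R')$ is additive for completed tensor products of reduced rings. It is unchanged on dividing both rings by a sequence as in {\rm(D1)}. If $R$ is finite over $\cO$, it equals $\ell_\cO(\Psi_\lambda(R))-\ell_\cO(\Psi_\lambda(R'))$. If $R$ is Gorenstein and $R'=R/I$, it equals $\ord_\lambda(\Ann_R I)$.
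\end{lemma}

\begin{proof}
The cotangent module of a tensor product is the direct sum of the cotangent modules, so (D2) gives the first claim. The classes of $\theta$ are linearly independent in both $\Phi_\lambda(R)$ and $\Phi_\lambda(R')$. Dividing by them therefore leaves the kernel unchanged, and (D1) gives the second claim. The third is the definition of the defect.

In dimension one the last claim is \cite[Lemma A.9]{BKM}. The general case follows because the annihilator commutes with division by $\theta$. This is \cite[Theorem 3.8(1)]{BKM}, whose proof uses only that $R$ is Gorenstein.
\end{proof}

Consider the ring
\[
\cS=W[u_1,u_2,u_3,u'_1,u'_2,u'_3]/(u'_ju_l:\ j\le l).
\]
Its spectrum is the reduced union of the four affine spaces
\[
F_i=\{u'_j=0\text{ for }j\le i,\quad u_j=0\text{ for }j>i\},\qquad 0\le i\le3 .
\]
The ideals are monomial, and $F_i$ meets $F_0\cup\dots\cup F_{i-1}$ exactly in $F_{i-1}\cap F_i$. So a function on $\Spec\cS$ is the same as a family of functions on the $F_i$ which agree on the $F_{i-1}\cap F_i$.

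\begin{proposition}\label{prop:chain}
Let $\lambda:\cS\to\cO$ lie on $F_i$ and on no other component, and let $\widehat\cS$ be the completion of $\cS\otimes_W\cO$ at $\lambda\bmod\varpi$. Put $d_j=\ord_\lambda(F_j)$ for $j\ne i$, with $F_{-1}=F_4=\varnothing$. Then $\widehat\cS\in\mathcal C_\cO$, and
\[
e\,\delta_\lambda(\widehat\cS)=\ord_\lambda(F_0\cap F_1\cap F_2)+\ord_\lambda(F_1\cap F_2\cap F_3).
\]
If $j=i\pm1$ and $\widehat\cS'$ is the quotient that defines $F_i\cup F_j$, then
\[
\Delta(\widehat\cS,\widehat\cS')=\max(d_{i-1},d_{i+1})-d_j .
\]
\end{proposition}

\begin{proof}
For $j\le l$ we have $u_ju_l=(u_j+u'_j)u_l$. Hence $1,u_1,u_2,u_3$ generate $\cS$ as a module over the polynomial ring in the three sums $u_j+u'_j$. Each of the four components maps isomorphically to the spectrum of this ring, so the generators form a basis. Thus $\cS$ is Cohen--Macaulay.

Put $c_j=\lambda(u_j+u'_j)$, and let $B$ be the quotient of $\widehat\cS$ by the three elements $u_j+u'_j-c_j$. The kernel of $\lambda$ on $B$ is generated by the $u'_j$ with $j\le i$ and the $u_l$ with $l>i$. Linearizing the relations gives
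\[
\Phi_\lambda(B)=\bigoplus_{j\le i}\cO/(c_j,\dots,c_i)\ \oplus\ \bigoplus_{l>i}\cO/(c_{i+1},\dots,c_l).
\]
The summands have lengths $d_{j-1}$ and $d_l$. The same calculation identifies this module with the torsion submodule of $\Phi_\lambda(\widehat\cS)$.

The element $1-u'_i/c_i-u_{i+1}/c_{i+1}$ of $B[1/p]$, with undefined terms omitted, kills the generators of $\ker\lambda$ and has augmentation $1$. It is therefore the idempotent of $\lambda$. Its denominator has valuation $\max(d_{i-1},d_{i+1})$. By (D1),
\begin{equation}\label{eq:chain}
e\,\delta_\lambda(\widehat\cS)=\sum_{j\ne i}d_j-\max(d_{i-1},d_{i+1}).
\end{equation}

Write $\gamma_j=\ord(c_j)$. For $i=0$ the right side of \eqref{eq:chain} is $\min(\gamma_1,\gamma_2)+\min(\gamma_1,\gamma_2,\gamma_3)$. For $i=1$ it is $\min(\gamma_1,\gamma_2)+\min(\gamma_2,\gamma_3)$. In both cases these are the orders of the two triple intersections. The cases $i=3,2$ are symmetric.

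Finally, $F_i\cup F_j$ is a hypersurface, and the torsion in its cotangent module has length $d_j$. Together with \eqref{eq:chain} this gives the formula for $\Delta$.
\end{proof}

\section{Galois deformation rings of tame type}\label{sec:galois}

In this section and the next, $\rhobar:G_{\Q_p}\to\GL_2(k)$ is any representation with determinant $\omega$. Let $R^\square$ be its lifting ring over $W$, with determinant $\varepsilon$. The tame inertial types of trivial determinant are
\[
\tau_{2a}=\omega^a\oplus\omega^{-a}\quad(0\le 2a\le p-1),\qquad
\tau_{2a-1}=\omega_2^{a(p-1)}\oplus\omega_2^{-a(p-1)}\quad(2\le 2a\le p-1).
\]
For $0\le j\le p-1$, let $C_j\subset\Spec R^\square$ be the reduced closure of the potentially Barsotti--Tate lifts of type $\tau_j$. Let $C_{-1}$ and $C_p$ be the closures of the weight two potentially semistable lifts with nonzero monodromy, of types $\tau_0$ and $\tau_{p-1}$ respectively. A ramified quadratic twist replaces $j$ by $p-1-j$. We define $R^\tm$ by
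\[
\Spec R^\tm=C_{-1}\cup C_0\cup\dots\cup C_p ,
\]
with the reduced structure.

For $1\le j\le p-1$ define Serre weights by
\[
s_{2a+1}=\Sym^{2a}\otimes{\det}^{-a},\qquad s_{2a}=\Sym^{p-1-2a}\otimes{\det}^a .
\]
If $s_j=\Sym^r\otimes\det^c$, then $r\le p-3$. Let $D_j\subset\Spec R^\square/p$ classify the lifts whose twist by $\omega^{-c}$ is Fontaine--Laffaille with weights $0$ and $r+1$.

A semisimple $\rhobar$ has an \emph{index} $m$, with $0\le m\le p-1$. It is $2a$ if $\rhobar$ contains $\omega_2^{1-a(p-1)}$ on inertia, and it is $2a+1$ if $\rhobar$ is $\omega^{1+a}\oplus\omega^{-a}$ on inertia. In all cases the two characters of inertia are distinct.

The following proposition collects known results.

\begin{proposition}\label{prop:known}
\begin{enumerate}
\item Each nonempty $D_j$, $1\le j\le p-1$, is formally smooth of dimension $4$ over $k$. If $\rhobar$ is semisimple of index $m$, it is nonempty exactly for $j\in\{m,m+1\}$. Otherwise at most one $D_j$ is nonempty. If $\rhobar$ is reducible, the points of $D_{2a+1}$ and $D_{2a}$ have a subcharacter which on inertia is $\omega^{1+a}$ and $\omega^{1-a}$ respectively.
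\item For $0\le j\le p-1$, the special fibre of $C_j$ is the reduced union of the $D_l$ with $l\in\{j,j+1\}$ and $1\le l\le p-1$. If it has two components, then $C_j\cong\Spec W[[x,y,t,z_1,z_2]]/(xy-p)$. Otherwise $C_j$ is empty or formally smooth over $W$.
\item $C_{-1}$ is nonempty exactly when $\rhobar$ is an extension of $\eta$ by $\eta\omega$, with $\eta$ unramified and $\eta^2=1$. It then classifies the lifts which are extensions of $\eta$ by $\eta\varepsilon$, and it is formally smooth of relative dimension $4$ over $W$. The scheme $D_0:=C_{-1}\cap C_0$ is empty or formally smooth of relative dimension $3$ over $W$. The twisted statements hold for $C_p$ and $D_p:=C_{p-1}\cap C_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is Fontaine--Laffaille theory, as is (2) for $j=0$ and $j=p-1$.

For the other $j$, the components of the special fibre are given by the geometric Breuil--M\'ezard theorem \cite{CEGS2}. The ring is computed in \cite{Sa} when $\rhobar$ has only scalar endomorphisms, and in \cite[Theorem 7.2.1]{EGS} when $\rhobar$ is generic. In general one argues as follows. Kisin's moduli space of finite flat models with descent data of type $\tau_j$ is projective over $R^\square$, has scheme-theoretic image $C_j$, and has local model $xy=p$ \cite{Ki,CEGS1}. The ratio of the two characters in $\tau_j$ has order at most $(p+1)/2$. After twisting the descent data by one of them, the models thus descend to a field of ramification index at most $(p+1)/2<p-1$. Over such a field they are unique, by Raynaud's theorem \cite{Ra}. So the moduli space is $C_j$ itself.

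Part (3) follows from Kummer theory. The group $H^1(\Q_p,\Z_p(1))$ is free of rank two, its formation commutes with change of coefficients, and the finite flat classes form the summand given by the units.
\end{proof}

Thus the nonempty $C_j$ are consecutive, and there are at most four of them. Both $C_{j-1}$ and $C_j$ contain $D_j$, for $0\le j\le p$.

\section{Computation of the local defect at $p$}\label{sec:local}

\subsection{Gluing the components}

\begin{theorem}\label{thm:glue}
The ring $R^\tm$ consists of all families $(r_j)$ of functions on the $C_j$ such that $r_{j-1}$ and $r_j$ agree on $D_j$ for $0\le j\le p$.
\end{theorem}

\begin{proof}
Every element of $R^\square$ gives such a family, and we must prove the converse. All tangent spaces below are those of special fibres. Two $W$-points $\rho_-,\rho_+$ of $R^\square$ define a tangent vector
\[
\partial(r)=\frac{r(\rho_+)-r(\rho_-)}p\bmod p ,
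\]
whose cocycle is $(\rho_+\rho_-^{-1}-1)/p\bmod p$. In Steps 1--3 we glue the components of $Y=C_0\cup\dots\cup C_{p-1}$.

\emph{Step 1: a transverse tangent vector.} Let $\rhobar$ be semisimple of index $m$, and let $K=\Q_{p^2}$. We construct two lifts $\rho_\pm$ over $W$ which are diagonal on $G_K$.

If $m=2a+1$, take sums of characters with determinant $\varepsilon$ whose first characters are $\varepsilon\omega^a$ and $\omega^{a+1}$ on inertia. If $m=2a$, induce from $K$ the two characters of $K^\times$ which send $p$ to $-1$ and a unit $z$ to
\[
z\,[\bar z]^{-a(p-1)}\qquad\text{and}\qquad z^{\mathrm{Frob}}\,[\bar z]^{-(a+1)(p-1)} .
\]
These characters have the same reduction. In both cases $\rho_-$ lies on $C_{\max(m-1,0)}$ and $\rho_+$ lies on $C_{\min(m+1,p-1)}$.

On wild inertia the ratio of the two characters is $\varepsilon$ or $z/z^{\mathrm{Frob}}$, and neither is trivial modulo $p^2$. So on $G_K$ the cocycle of $\partial$ is diagonal, and its entries are ramified homomorphisms to $k$.

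On the other hand, consider a tangent vector to some $D_j$. A diagonal entry of its cocycle on $G_K$ defines a self-extension of a character. This is a subquotient of the deformation, so it is Fontaine--Laffaille after twist, and therefore the entry is unramified. We conclude that $\partial$ does not lie in the sum of the tangent spaces of the $D_j$, $1\le j\le p-1$.

\emph{Step 2: $Y$ has three components.} Then $\rhobar$ is semisimple and $1\le m\le p-2$. Let $A_\pm$ be the rings of $C_{m\pm1}$. Their special fibres are $D_m$ and $D_{m+1}$, which lie in $C_m$. So the ideal $I$ of $C_m$ in $Y$ is a submodule of $pA_-\oplus pA_+$, and we must show that it is the whole module. By Nakayama's lemma it suffices to show that
\[
\nu:I\to k^2,\qquad (r_-,r_+)\mapsto(r_-/p,\,r_+/p)\bmod\mathfrak m
\]
is surjective.

Lift the functions $x,y$ on $C_m$ to $\tilde x,\tilde y\in R^\square$. In each of $A_\pm$, one of these is divisible by $p$ and the other lies in the maximal ideal. Hence $p-\tilde x\tilde y$ is an element of $I$ with image $(1,1)$.

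The tangent space of $C_m$ is the sum of those of $D_m$ and $D_{m+1}$. By Step 1 there is therefore an $r\in I$ with $\partial(r)\ne0$. But $\partial(r)$ is the difference of the two coordinates of $\nu(r)$. So $\nu$ is surjective.

\emph{Step 3: $Y$ has two components.} Call them $C$ and $C'$. They are formally smooth, with the same special fibre $D_j$. The ideal of $C\cap C'$ in $C'$ has the form $p\mathfrak b$, and we must show that $\mathfrak b$ is the unit ideal. If it is not, then every $W$-point of $C'$ lies on $C$ modulo $p^2$.

If $\rhobar$ is semisimple, so that $m=0$ or $m=p-1$, this makes $\partial$ tangent to $D_j$, contrary to Step 1.

Suppose that $\rhobar$ is a nonsplit extension. One of $j-1,j$ is odd, and it is the index $m$ of $\rhobar^{\mathrm{ss}}$. We take $C'=C_m$. The other component $C$ has principal series type. The potentially crystalline ordinary extensions of that type form a closed subscheme of $C$ of full dimension, so they fill $C$. It is therefore enough to prove:
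\begin{equation}\label{eq:irred}
\text{no $W$-point of $C_m$ is reducible modulo $p^2$.}
\end{equation}
If such a point were upper triangular modulo $p^2$, conjugation by $\mathrm{diag}(p,1)$ would give a lift of $\rhobar^{\mathrm{ss}}$ over $W$ of type $\tau_m$. By Proposition~\ref{prop:known}, the ring of type $\tau_m$ for $\rhobar^{\mathrm{ss}}$ is $W[[x,y,t,z_1,z_2]]/(xy-p)$. This has no $W$-point, which proves \eqref{eq:irred}.

\emph{Step 4: the Steinberg component.} At most one of $C_{-1},C_p$ is nonempty, and by twisting we may suppose that it is $C_{-1}$. If $C_0$ is empty then so is $Y$, and there is nothing to prove. Otherwise we must show that $C_{-1}\cap Y=D_0$. Since $D_0$ is a smooth divisor in $C_{-1}$, it suffices to find a tangent vector to $C_{-1}$ which is not tangent to $Y$. We take one whose extension class is not finite flat.

By Steps 2 and 3, the ideal of $C_1$ in $Y$ is principal modulo $(p,\mathfrak m^2)$. So the tangent space of $Y$ is spanned by that of $C_1$ and any one further tangent vector to $Y$.

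If $\rhobar$ is split, we take for the further vector the $\partial$ of Step 1. The component in $H^1(\Q_p,\omega)$ is zero for $\partial$ and for vectors tangent to $D_2$, and it is finite flat for vectors tangent to $D_1$. So it is finite flat for all vectors tangent to $Y$.

If $\rhobar$ is nonsplit, we take the vector defined by $W$-points of $C_0$ and $C_1$. By \eqref{eq:irred}, its lower left entry is nonzero in $H^1(\Q_p,\omega^{-1})$. This entry vanishes for vectors tangent to $C_{-1}$ or to $D_1$. Hence a vector tangent to both $C_{-1}$ and $Y$ is tangent to $D_1$, and so is finite flat.
\end{proof}

Since $p$ vanishes on $D_1,\dots,D_{p-1}$, we obtain the following.

\begin{corollary}\label{cor:idem}
Let $J$ be $\{-1,0\}$, or $\{p-1,p\}$, or $\{j\}$ with $1\le j\le p-2$. The function which is $p$ on the $C_j$ with $j\in J$, and $0$ on the other components, belongs to $R^\tm$.
\end{corollary}

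\subsection{A presentation and the defect}

\begin{proposition}\label{prop:pres}
Suppose that $R^\tm$ has at least two components. Then it is a power series ring in two variables over the completion at a $k$-point of
\[
\cS/(h),\qquad h=u'_2+u_2u'_3+u_3-p .
\]
Its consecutive components correspond to consecutive $F_j$.
\end{proposition}

\begin{proof}
Rename $(u'_1,u_1,u'_2,u_2,u'_3,u_3)$ as $(b,t,\beta,y,x,\alpha)$. The element $h$ is nonzero on each $F_j$ and each $F_{j-1}\cap F_j$. So $\cS/(h)$ is again obtained by gluing its components $F'_j=F_j\cap\{h=0\}$ in order. They are:
\[
\begin{array}{lll}
F'_0: & W[b,x], & \beta=p,\ \ t=y=\alpha=0;\\
F'_1: & W[t,x], & \beta=p,\ \ b=y=\alpha=0;\\
F'_2: & W[t,x,y]/(xy-p), & b=\beta=\alpha=0;\\
F'_3: & W[t,y], & \alpha=p,\ \ b=\beta=x=0.
\end{array}
\]

After a twist, $C_p$ is empty. Put $X_0=C_{-1}$, and let $X_1,X_2,X_3$ be the components of $Y$ in order, with $X_3$ possibly empty. We complete at the point with $t=1$ if $X_0$ is empty, with $x=1$ if $X_3$ is empty, and with all other coordinates zero.

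By Proposition~\ref{prop:known}, there are functions $t,x,y,z_1,z_2$ on $X_2$ which identify it with the completion of $F'_2\times\mathbf A^2$, with $y$ defining $X_1\cap X_2$. If $X_0$ is nonempty, we can arrange that $t$ defines $D_0\otimes k$ inside $X_1\cap X_2=D_1$. Indeed, the smooth divisors $D_0\otimes k$ and $D_1\cap D_2$ of $D_1$ are transverse when both are nonempty: the first is a condition on the unramified quotient character, and the second is the vanishing of the extension class.

Now extend $t,y,z_1,z_2$ from $X_2\cap X_3$ to $X_3$. Extend $t,x,z_1,z_2$ from $X_1\cap X_2$ to $X_1$, in such a way that $t$ defines $X_0\cap X_1$. Extend $x,z_1,z_2$ from there to $X_0$, and let $b$ define $X_0\cap X_1$ in $X_0$. These functions identify the components and the gluing loci with those in the table. Theorem~\ref{thm:glue} finishes the proof.
\end{proof}

From now on we extend scalars from $W$ to $\cO$. For a set $J$ of indices, let $R^J$ be the quotient of $R^\tm$ which defines the union of the $C_j$ with $j\in J$.

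\begin{theorem}\label{thm:local}
The ring $R^\tm$ is reduced, Cohen--Macaulay and flat over $\cO$ of relative dimension $4$, and its components are geometrically integral. Let $\lambda$ be an $\cO$-point which lies on $C_i$ and on no other component. Then
\[
\delta_\lambda(R^\tm)=\frac{n_p+n'_p}e .
\]
If $J=\{i,j\}$ with $j=i\pm1$, then $R^J$ is a complete intersection, and
\[
\Delta(R^\tm,R^J)=\max(d_{i-1},d_{i+1})-d_j .
\]
\end{theorem}

\begin{proof}
If there is only one component, then $\rhobar$ is a twist of a tr\`es ramifi\'ee extension. The ring is smooth and all the numbers vanish. Otherwise we apply Propositions~\ref{prop:pres} and~\ref{prop:chain}. Dividing by $h$ and adding variables changes neither $\delta_\lambda$ nor $\Delta$, by (D1) and Lemma~\ref{lem:Delta}. It remains to identify the two triple intersections.

The scheme $X_0\cap X_1\cap X_2$ is $D_0\otimes k$, and $\ord_\lambda(D_0\otimes k)=n'_p$ by definition.

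The scheme $X_1\cap X_2\cap X_3$ is empty unless $\rhobar$ is semisimple of index $1\le m\le p-2$. When it is empty, either $\rhobar$ is wildly ramified or we are in the exceptional case of the definition of $n_p$. So $n_p=0$. When it is nonempty it equals $D_m\cap D_{m+1}$, which is formally smooth of dimension $3$ over $k$.

We compare this with the locus of tamely ramified lifts. That locus is killed by $p$, because the determinant is $\varepsilon$. On $G_{\Q_{p^2}}$, a tame lift is a sum of unramified twists of the two characters of $\rhobar$. Hence the tame locus is contained in $D_m\cap D_{m+1}$. It has dimension $3$: there are three framing parameters if $\rhobar$ is irreducible, and two framing parameters and one unramified twist if $\rhobar$ is split. So the two schemes coincide, and $\ord_\lambda(X_1\cap X_2\cap X_3)=n_p$.
\end{proof}

\section{Wiles defect of Hecke algebras}\label{sec:global}

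We use the setting of \cite[\S6]{BKM}, changed only above $p$. Let $F$ be a totally real field in which $p$ is unramified. Let $\rho:G_F\to\GL_2(\cO)$ have determinant $\varepsilon$ and come from a Hilbert modular form of parallel weight two. Assume that $\rhobar|_{G_{F(\zeta_p)}}$ is absolutely irreducible. If $p=5$ and $F\ne\Q$, assume also that its projective image is not $\mathrm{PSL}_2(\F_5)$.

Let $\Sigma$ be a finite set of places prime to $p$, containing those at which $\rho$ ramifies. At each $v\in\Sigma$ fix one of the conditions $\min$, $\st$, $\uni$, $\fun$, $\square$ of \cite{BKM}, satisfied by $\rho$ and subject to the assumptions made there. They stand for minimal, Steinberg, unipotent, unipotent with a Frobenius eigenvalue, and unrestricted. In particular $\rho$ is Steinberg at the places of $\Sigma^\st\cup\Sigma^\uni\cup\Sigma^\fun$. The quaternion algebra has finite ramification set $\Sigma^\st$, and the level away from $p$ is that of \cite{BKM}.

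Let $\Sigma^\tm$ be a set of places $v\mid p$ with $F_v=\Q_p$, at which the conductor of the form divides $v^2$. At these places we use the level $U_0(v^2)$ and the ring $R_v^\tm$. At the other places above $p$ we assume that the form is unramified, and we use the flat lifting ring. Let $R_\loc$ be the completed tensor product of the local rings, and let $R$ be the global deformation ring. Let $\T$ be the localized Hecke algebra with fixed determinant, generated by the operators at the places outside $\Sigma$ and prime to $p$, and by the $U_v$ for $v\in\Sigma^\fun$. The integers $n_v$ and $n'_v$ are defined as in the introduction.

\begin{theorem}\label{thm:main}
The map $R\to\T$ is an isomorphism, and $R$ is the quotient of a power series ring over $R_\loc$ by a sequence as in {\rm(D1)}. Moreover
\[
\delta_\lambda(\T)=\sum_{v\in\Sigma^\tm}\frac{n_v+n'_v}e+\sum_{v\in\Sigma^\st}\frac{2n_v}e+\sum_{v\in\Sigma^\fun}\frac{3n_v}e+\sum_{v\in\Sigma^\uni}\frac{n_v}e .
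\]
\end{theorem}

\begin{proof}
The first sentence is proved by the patching argument of \cite[Theorem 6.4]{BKM}. That argument needs the following four facts about the rings above $p$.

First, the Galois representations of the forms of the given level define points of these rings. This is local-global compatibility at $p$ \cite{Ki2}, because a generic representation of $\mathrm{PGL}_2(\Q_p)$ has a vector fixed by $U_0(p^2)$ exactly when its type is tame.

Second, the rings are reduced, flat and Cohen--Macaulay, of relative dimension $3+[F_v:\Q_p]$, with geometrically integral components. This is Theorem~\ref{thm:local}.

Third, they are formally smooth at automorphic points. In characteristic zero the $C_j$ are smooth, and they meet only along $D_0$ and $D_p$. There the Weil--Deligne representation has zero monodromy and Frobenius eigenvalues of ratio $p$, so it does not come from a cusp form.

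Fourth, each component of $\Spec R_\loc$ contains an automorphic point. This is the existence of modular lifts of parallel weight two with prescribed local behaviour. It holds under our assumptions on $\rhobar$ by \cite[Corollary 3.1.7]{Gee} and \cite[Th\'eor\`eme 3.2.2]{BD}; the latter allows nonzero monodromy above $p$.

For $F=\Q$ no condition at $5$ is needed in the fourth fact. The global ring attached to a component has dimension at least one, so it suffices that it be finite over $\cO$ and that its points be modular. For $C_{-1}$ and $C_p$ both statements follow, after a twist, from the ordinary case of \cite{Di}. The special fibre of any other $C_j$ is covered by Fontaine--Laffaille loci, so finiteness follows from \cite{DFG}, and modularity follows from \cite{Ki}.

By (D1) and (D2), $\delta_\lambda(\T)$ is now the sum of the local defects. They are given by Theorem~\ref{thm:local} at $\Sigma^\tm$, and by \cite[\S5]{BKM} at the other places.
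\end{proof}

To obtain \eqref{eq:ring}, take $F=\Q$, with the condition $\st$ at $q\mid Q$, the condition $\fun$ at $\ell\,\|\,N$, and the condition $\square$ at $\ell^2\mid N$. At the last primes $f$ has the largest conductor possible for a lift of $\rhobar$, and $U_\ell=0$ in the local component. So the Hecke algebra is that of Theorem~\ref{thm:intro}.

Still with $F=\Q$, let $J=\{i,j\}$ be as in Theorem~\ref{thm:local}. Let $\T_J$ be the image of $\T$ in the factor of $\T[1/p]$ belonging to the eigenforms on $C_i\cup C_j$. Since $R^J$ is Cohen--Macaulay of the same dimension as $R^\tm$, the patching sequence, followed by $\varpi$, remains regular when $R^\tm$ is replaced by $R^J$. Thus $\T\otimes_{R^\tm}R^J$ is flat over $\cO$, and it equals $\T_J$. Lemma~\ref{lem:Delta} gives
\begin{equation}\label{eq:change}
\ell_\cO(\Psi_\lambda(\T))-\ell_\cO(\Psi_\lambda(\T_J))=\max(d_{i-1},d_{i+1})-d_j .
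\end{equation}

\section{Cohomological defects and modular degrees}\label{sec:coh}

In this section $F=\Q$, and $f$ is a newform of level $\Gamma_0(p^2M)$ with $p\nmid M$. Each eigenform of this level lies on exactly one component $C_j$ for its own residual representation. We call $j$ its \emph{position}; it does not depend on the choice of lattice. The forms that are new at $p$ are those of position at least $1$. Let $i$ be the position of $f$. We make no assumption on $\rhobar$ until \S\ref{sec:exact}.

\subsection{Splitting the cohomology}

Let $G=\mathrm{PGL}_2(\F_p)$, with diagonal torus $T$. The group $U_0(p^2)$ is conjugate to the preimage of $T$ in $\GL_2(\Z_p)$, and the Atkin--Lehner involution $w=w_{p^2}$ then becomes the Weyl element.

We recall the Brauer tree of $G$. For $1\le j\le p-2$, the representation $\sigma_j$ of $G$ attached to $\tau_j$ has reduction $s_j+s_{j+1}$. The trivial character $\sigma_0$ and the quadratic character $\sigma_{p-1}$ reduce to $s_1$ and $s_{p-1}$. So the projective cover $P_j$ of $s_j$ over $\Z_p$ has constituents $\sigma_{j-1}$ and $\sigma_j$. Let $P_0$ be the Steinberg lattice and $P_p$ its quadratic twist. For every $0\le j\le p$, cohomology with coefficients in $P_j$ then involves only the positions $j-1$ and $j$. Counting $T$-fixed vectors in the simple modules gives
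\begin{equation}\label{eq:proj}
\Z_p[G/T]\cong P_0^{\oplus2}\oplus P_1\oplus P_3\oplus\dots\oplus P_p .
\end{equation}

This has two consequences. First, the integral cohomology at level $\Gamma_0(p^2)$ has a Hecke-stable direct summand which contains $f$ and involves only the positions $i$ and $i^*$. Its complement does not contain $f$. This holds for Shimura curves as well as modular curves.

Second, $w$ has the same sign on all $p$-new eigenforms of position $i$ or $i^*$. Indeed, the projective module for this pair is a summand of just one eigenspace of $w$ on $\Z_p[G/T]$, and each of its constituents occurs only once in $\Q_p[G/T]$.

Let $S=S_2(\Gamma_0(p^2M),\cO)$ be the lattice of forms with integral $q$-expansion at $\infty$. For a set $J$ of positions, let $S_J$ consist of the forms in $S$ which are killed by $U_p$ and involve only positions in $J$. Define $r(f)$, $r_J(f)$ and $m(f)$ as the least $n$ such that $\varpi^n\mathbf 1_f$ preserves $S$, $S_J$ and $H^1(X_0(p^2M),\cO)$ respectively.

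\begin{lemma}\label{lem:neron}
If $i\in J\subset\{i,i^*\}$ and $0\notin J$, then $r_J(f)\le m(f)$.
\end{lemma}

\begin{proof}
Choose a prime $\ell\ge5$ with $\ell\nmid pM$ and $\ell\not\equiv\pm1\pmod p$. Let $X$ be the smooth curve over $\Z_p$ of level $\Gamma_0(M)\cap\Gamma_1(\ell)$. Let $\cX\to X$ be the regular curve obtained by adding level $\Gamma_0(p^2)$ \cite{KM}.

The lattice $L=H^0(\cX,\omega_{\cX/\Z_p})$ is the module of N\'eron differentials of the Jacobian, so every endomorphism of the Jacobian preserves it. Now $\End(J_0(p^2M))$ is saturated in the endomorphism ring of the cohomology. Hence $\varpi^{m(f)}\mathbf 1_f$ lies in $\End(J_0(p^2M))\otimes\cO$. Since the auxiliary level has index prime to $p$, this element preserves the forms of level $\Gamma_0(p^2M)$ in $L\otimes\cO$. These forms lie in $S$. So it suffices to prove that $S_J\subset L\otimes\cO$.

We show that $L$ contains every $p$-new eigenvector $g$ of $w$ with $q$-expansion in $\Z_p[[q]]$. The special fibre of $\cX$ is $Z_\infty+(p-1)Z+Z_0$. The components meet at the supersingular points, where the equation is
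\[
(x^{p^2}-y)(x-y)^{p-1}(x-y^{p^2})=0 ,
\]
and $Z$ maps isomorphically to $X_{\F_p}$ \cite[\S13.4]{KM}. The differential $g$ has no pole along $Z_\infty$. Applying $w$, it has none along $Z_0$. Suppose that it has a pole of order $n\ge1$ along $Z$.

Let $d$ be the degree of the Hodge bundle of $X$, and let $c>0$ be the number of cusps. There are $(p-1)d$ supersingular points, so $Z^2=-2d$. By adjunction and the Kodaira--Spencer isomorphism,
\[
\deg\omega_{\cX/\Z_p}(nZ)|_Z=(2d-c)-2(n-1)d .
\]
This line bundle has a nonzero section, so $n=1$, and $g$ has a nonzero residue in $H^0(Z,\Omega^1_Z)$. The trace of $g$ to $X$ then has a simple pole along the special fibre. Its residue is the trace of the residue of $g$ under the isomorphism $Z\to X_{\F_p}$, and so is nonzero. But the trace of a $p$-new form vanishes. This contradiction shows that $g\in L$.
\end{proof}

\subsection{The conjecture of Agashe, Ribet and Stein}

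\begin{theorem}\label{thm:bound}
For every newform $f$ of weight two and level $\Gamma_0(p^2M)$, we have $r(f)\le m(f)+e$.
\end{theorem}

\begin{proof}
Let $J=\{i\}$ if $i\le p-2$, and $J=\{p-1,p\}$ otherwise. Let $\mathbf 1_J$ be the projector onto the forms with position in $J$. Let $\T'$ be the reduced $\cO$-algebra generated by the $T_\ell$ with $\ell\nmid pM$. It contains the traces of all elements of $G_\Q$. We claim that $p\mathbf 1_J\in\T'$, and we check this at each maximal ideal $\mathfrak n$.

If the residual representation at $\mathfrak n$ is irreducible on $G_{\Q_p}$, there is a Galois representation over $\T'_{\mathfrak n}$. It gives a map $R^\tm\to\T'_{\mathfrak n}$, and Corollary~\ref{cor:idem} applies.

Otherwise the semisimplification on $G_{\Q_p}$ is $\chi_1\oplus\chi_2$. Choose $\sigma$ with $\chi_1(\sigma)\ne\chi_2(\sigma)$. Write the local representation of each eigenform as $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in an eigenbasis for $\sigma$. The eigenvalues of $\sigma$ lie in $\T'_{\mathfrak n}$ by Hensel's lemma. The traces of $g$ and $\sigma g$ then show that $a(g)$ and $d(g)$ lie in $\T'_{\mathfrak n}$. Hence
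\[
b(g)c(g')=a(gg')-a(g)a(g')
\]
lies in its maximal ideal. After extending scalars and rescaling a basis vector, each of these representations is thus a lift of $\chi_1\oplus\chi_2$.

By Corollary~\ref{cor:idem}, the function $p\mathbf 1_J$ on such lifts is given by a power series $\Theta$ in the matrix entries of finitely many elements of $G_{\Q_p}$. At any one lift, its value is unchanged when $(b,c)$ is replaced by $(ub,u^{-1}c)$, for every unit $u$. So we may discard the monomials of $\Theta$ whose degrees in $b$ and $c$ differ. What remains is a power series in the diagonal entries and the products $b(g)c(g')$. It converges in $\T'_{\mathfrak n}$, and this proves the claim.

For $g\in S$ we now have $p\mathbf 1_Jg\in S_J$. Therefore $r(f)\le r_J(f)+e$, and Lemma~\ref{lem:neron} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ARS}(1)]
Since $p\ge5$, we have $\ord_p(N_A)\le2$. The case $\ord_p(N_A)\le1$ is \cite[Theorem 2.1]{ARS}. In the remaining case, $r_A$ and $m_A$ are the denominators of $\mathbf 1_f$ in the Hecke algebra and in $\End(J_0(N_A))$ \cite{ARS}. So $r(f)=\ord(r_A)$ and $m(f)=\ord(m_A)$, and Theorem~\ref{thm:bound} applies.
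\end{proof}

\subsection{The exact formula}\label{sec:exact}

Assume now that $\rhobar|_{G_{\Q(\zeta_p)}}$ is absolutely irreducible, and put $J=\{i,i^*\}$. For a factorization $M=NQ$ as in Theorem~\ref{thm:intro}, write $\T^Q$ and $H^Q$ for the Hecke algebra and the cohomology. Let $m^Q(f)$ be the least $n$ such that $\varpi^n\mathbf 1_f$ preserves $H^Q$. Thus $m^1(f)=m(f)$.

\begin{proposition}\label{prop:edge}
We have $m^Q(f)=\ell_\cO(\Psi_\lambda(\T^Q_J))$.
\end{proposition}

\begin{proof}
By \eqref{eq:proj}, the form $f$ occurs only in a summand of $H^Q$ on which $\T^Q$ acts through $\T^Q_J$. This gives the inequality $\le$. We prove the opposite one in three cases.

\emph{Case 1: $Q=1$, and either $i\ge2$ or $C_0$ is empty.} If $i=1$ we may drop $0$ from $J$ without changing $\T^1_J$. The pairing $(t,g)\mapsto a_1(tg)$ identifies the localization of $S_J$ with the dual of $\T^1_J$. So $\ell_\cO(\Psi_\lambda(\T^1_J))=r_J(f)$, and Lemma~\ref{lem:neron} applies.

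\emph{Case 2: $Q=1$, $i=1$ and $C_0$ is nonempty.} Let $\rho_\T$ be the Galois representation over $\T^1$. For a finitely generated $\Z_p[G]$-module $V$, put
\[
\mathcal M(V)=\Hom_{\T^1[G_\Q]}\big(\rho_\T,H^1(Y_0(M),V\otimes\cO)_{\mathfrak m}\big).
\]
This is an exact functor, because $\rhobar$ is irreducible. It suffices to show that $\mathcal M(P_1)$ is cyclic, for then it is free over $\T^1_J$.

The module $P_1$ is the fibre product over $s_1=\F_p$ of $\Z_p$ and a lattice $\Lambda$ in $\sigma_1$. Let $\Lambda'$ be the kernel of $\Lambda\to s_1$, so that $\Lambda'/p\Lambda=s_2$. On $C_1$ write $p=xy$, where $y$ defines $D_1$ and $x$ defines $D_2$; take $x=1$ if $D_2$ is empty.

For $j=1,2$, the module $\mathcal M(s_j)$ is a quotient of modules of type $\tau_{j-1}$ and of type $\tau_j$. It is therefore killed by the ideal of $C_{j-1}\cap C_j$, which is $D_j$ by Theorem~\ref{thm:glue}. Hence
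\[
y\mathcal M(\Lambda)\subset\mathcal M(\Lambda'),\qquad x\mathcal M(\Lambda')\subset xy\,\mathcal M(\Lambda).
\]
As $x$ acts injectively, $\mathcal M(\Lambda)/y=\mathcal M(s_1)$.

The module $\mathcal M(s_1)$ is cyclic, by multiplicity one at level prime to $p$ \cite[Theorem 2.1]{Wiles}. Let $z\in\mathcal M(P_1)$ map to a generator of it. By Nakayama's lemma, the images of $z$ generate $\mathcal M(\Lambda)$ and $\mathcal M(\Z_p)$. The kernel of $\mathcal M(P_1)\to\mathcal M(\Lambda)$ is $p\mathcal M(\Z_p)$. It is generated by $p\mathbf 1_{\{-1,0\}}z$, which lies in $\T^1z$ by Corollary~\ref{cor:idem}. So $z$ generates $\mathcal M(P_1)$.

\emph{Case 3: $Q$ is arbitrary.} We use the method of \cite[\S7]{BKM}. For $q\mid Q$, let $\mu_q$ be the largest $n$ such that $\rho\bmod\varpi^n$ is unramified at $q$. The inequality of Ribet and Takahashi \cite[Theorem 2]{RT}, in the form for newforms used in the proof of \cite[Theorem 7.4]{BKM}, is
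\[
m^1(f)\le m^Q(f)+\sum_{q\mid Q}\mu_q .
\]
It comes from Ribet's exact sequence of character groups at the primes dividing $Q$, and puts no condition on the level at $p$.

On the other hand, $\Delta(R_q^\fun,R_q^\st)=\mu_q$. If $\rhobar$ is ramified at $q$, the two rings agree and $\mu_q=0$. Otherwise $R_q^\fun$ is reduced and Gorenstein, and its spectrum is the union of the Steinberg and unramified components \cite[\S\S4--5]{BKM}. The annihilator of the ideal of the first is the ideal of the second, so Lemma~\ref{lem:Delta} gives the value $\mu_q$. The same lemma and Theorem~\ref{thm:main} now give
\[
\ell_\cO(\Psi_\lambda(\T^1_J))=\ell_\cO(\Psi_\lambda(\T^Q_J))+\sum_{q\mid Q}\mu_q .
\]
The left side is $m^1(f)$ by Cases 1 and 2. Comparing the two displays finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Formula \eqref{eq:ring} was proved in \S\ref{sec:global}. By Proposition~\ref{prop:edge} and \eqref{eq:change},
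\[
e\,\delta_\lambda(H)-e\,\delta_\lambda(\T)=\ell_\cO(\Psi_\lambda(\T))-\ell_\cO(\Psi_\lambda(\T_J))=\max(d_{i'},d_{i^*})-d_{i^*}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ARS}(2)]
By \cite[Theorem 2.1]{ARS} we may assume that $p^2\,\|\,N_A$. Removing the coefficients of index divisible by $p$ projects $S$ onto the kernel of $U_p$, and changes a form only by an oldform. Hence $r(f)=\ell_\cO(\Psi_\lambda(\T^1))$. We take $\cO=W$, so that $d_{i'}\le1$. By \eqref{eq:module}, $p$ divides $r_A/m_A$ exactly when $C_{i'}$ is nonempty and $C_{i^*}$ is empty.

For type $\mathrm I_n^*$ with $n>0$ we have $i=p$, and there is no component $C_{i'}$. For type $\mathrm I_0^*$ we have $i=p-1$, and $C_{i'}$ is nonempty because it contains $D_{p-1}$. By Proposition~\ref{prop:known}(3), $C_{i^*}=C_p$ is nonempty exactly when the twist with good reduction has $a_p\equiv\pm1$.

For the other types, $1\le i\le p-2$. Since $C_i$ has a $W$-point, exactly one of $D_i,D_{i+1}$ is nonempty. Suppose that the type is $\mathrm{II}$, $\mathrm{III}$ or $\mathrm{IV}$, so that the minimal discriminant has valuation $v=2$, $3$ or $4$. Let $a$ be whichever of $(p-1)v/12$ and $(p+1)v/12$ is an integer. Then $\{i,i'\}=\{2a-1,2a\}$.

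By \cite[Propositions 1 and 2]{Kr}, inertia acts on $A[p]$ either with a subcharacter $\omega^{1-a}$, or through $\omega_2^{1-a(p-1)}$ and its conjugate. So the nonempty divisor is $D_{2a}=C_i\cap C_{i'}$, and $p$ divides $r_A/m_A$.

The types $\mathrm{IV}^*$, $\mathrm{III}^*$ and $\mathrm{II}^*$ arise from these by a ramified quadratic twist. The map $j\mapsto p-1-j$ preserves parity and reverses order, so it exchanges the roles of $i'$ and $i^*$. For these types, therefore, $p$ does not divide $r_A/m_A$.
\end{proof}

\end{document}
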